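\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Dist}{Dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Critical regularity in Denjoy's theorem\\ for commuting circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Free actions of $\Z^d$ by circle diffeomorphisms of class $C^{1+\tau}$ are known to be minimal if $\tau>1/d$, and may have wandering intervals if $\tau<1/d$. We settle the critical case: for every $d\geq2$ there is a free action of class $C^{1+1/d}$ with a wandering interval. More generally, suppose that the derivative of the $j$-th generator has modulus of continuity $\omega_j(t)=t^{\tau_j}(\log 1/t)^{-\beta_j}$, with $0<\tau_j<1$. We prove that all such free actions are minimal if and only if $\omega_1(t)\cdots\omega_d(t)=O\big(t(\log 1/t)^{1-d}\big)$. The examples are obtained by repeatedly inserting length along an orbit.
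\end{abstract}

\section{Introduction}\label{INTRO}

Let $\T=\R/\Z$ and let $f_1,\dots,f_d$ be $d\geq 2$ commuting orientation-preserving $C^1$ diffeomorphisms of $\T$. They define an action of $\Z^d$, in which $g=(g_1,\dots,g_d)$ acts by $f_g:=f_1^{g_1}\circ\dots\circ f_d^{g_d}$. The action is \emph{free} if $f_g$ has no fixed point for $g\neq0$. In that case the vector $\alpha$ of the rotation numbers is \emph{totally irrational}, that is, $1,\alpha_1,\dots,\alpha_d$ are linearly independent over $\Q$. Moreover, there is a continuous monotone map $\pi:\T\to\T$ of degree one such that
\begin{equation}\label{SEMI}
\pi\circ f_g=\pi+g\cdot\alpha\qquad\forall\,g\in\Z^d;
\end{equation}
see \cite{N11}. If $\pi$ is injective, the action is minimal. Otherwise some fibre of $\pi$ is a \emph{wandering interval}, whose images are pairwise disjoint, and the minimal set is a Cantor set. The action is then called \emph{exceptional}.

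For a single diffeomorphism with irrational rotation number, Denjoy \cite{D32} proved that a Lipschitz derivative excludes wandering intervals, whereas a H\"older derivative does not \cite{H79}. With several generators less regularity is needed. Deroin, Kleptsyn and Navas \cite{DKN07} proved that free actions of class $C^{1+\tau}$ are minimal when $\tau>1/d$, and that exceptional ones exist when $\tau<1/d$. Kleptsyn and Navas \cite{KN08} extended this to generators of classes $C^{1+\tau_j}$, the two cases being $\sum\tau_j>1$ and $\sum\tau_j<1$.

These works leave open the critical case $\sum\tau_j=1$, and in particular the class $C^{1+1/d}$. Two facts point towards minimality. One is Denjoy's theorem, which is the critical case for one generator. The other is the theorem of Navas \cite{N13} that the companion statement on the interval, the generalized Kopell lemma, extends to the critical exponent. In the opposite direction, Kim and Koberda \cite{KK20} constructed exceptional actions whose derivatives have modulus of continuity $\omega$ when $\omega^{-d}$ is integrable at $0$, under mild assumptions on $\omega$. This covers $t^{1/d}(\log1/t)^{s}$ for $s>1/d$, but not $t^{1/d}$. For one generator, Prasad \cite{P26} has recently obtained wandering intervals for every concave modulus weaker than Lipschitz, by taking limits of periodic diffeomorphisms.

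In this paper we show that minimality fails in the critical case, and we find the exact logarithmic correction that restores it.

\begin{definition}{\bf (Regularity classes)}
For $1\leq j\leq d$ let $\tau_j\in(0,1)$ and $\beta_j\in\R$. Let $\omega_j$ be a bounded, concave, non-decreasing function on $[0,\infty)$ such that $\omega_j(0)=0$ and
\[
\omega_j(t)=t^{\tau_j}(\log1/t)^{-\beta_j}\qquad\text{for all small }t>0.
\]
An action is \emph{of class} $(\omega_1,\dots,\omega_d)$ if there is $C>0$ such that
\begin{equation}\label{CLASS}
|\log Df_j(x)-\log Df_j(y)|\leq C\,\omega_j(|x-y|)\qquad\forall\,x,y\in\R,\quad 1\leq j\leq d.
\end{equation}
\end{definition}

\noindent When $\beta_j=0$, inequality \eqref{CLASS} says that $f_j$ is of class $C^{1+\tau_j}$. The threshold turns out to be the condition
\begin{equation}\label{THRESHOLD}
\omega_1(t)\cdots\omega_d(t)=O\big(t\,(\log1/t)^{1-d}\big)\qquad\text{as }t\to0.
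\end{equation}
It holds if and only if either $\sum\tau_j>1$, or $\sum\tau_j=1$ and $\sum\beta_j\geq d-1$.

\begin{theorem}\label{TH} Let $d\geq2$.

1) If \eqref{THRESHOLD} holds, then every free action of $\Z^d$ of class $(\omega_1,\dots,\omega_d)$ is minimal.

2) If \eqref{THRESHOLD} fails, then there is an exceptional free action of $\Z^d$ of class $(\omega_1,\dots,\omega_d)$.
\end{theorem}

\begin{corollary}\label{COR}
Let $d\geq2$ and let $\tau_1,\dots,\tau_d$ be positive numbers with sum $1$. There is an exceptional free action of $\Z^d$ such that each $f_j$ is of class $C^{1+\tau_j}$. In particular, there is one of class $C^{1+1/d}$.
\end{corollary}

For equal moduli with $\tau_j=1/d$, the examples of \cite{KK20} require $\sum\beta_j<-1$. Part 2) extends this range to $\sum\beta_j<d-1$, and part 1) shows that it cannot be extended further.

The proof of part 1) uses the random paths of \cite{DKN07}. As in \cite{N13}, the distortion along these paths is only known to grow slowly. We compensate for its growth by counting the closest returns of the rotations and their multiples.

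For part 2) our construction resembles the scheme that Catsigeras, Guiraud and Meyroneinc \cite[Section 3]{CGM} use to construct piecewise contractions of maximal complexity. They turn Denjoy's surgery into an induction step. Prescribed lengths are inserted along an orbit, the existing lengths are kept, and a fixed list of properties passes from the old map to the new one, so that the surgery can be repeated. Here each step inserts length around a long finite piece of an orbit, and successive steps work at different scales. Keeping the existing lengths is essential: no distance decreases, so the continuity estimates of the earlier steps remain valid. The wandering interval appears only in the limit.

Section \ref{SMIN} contains the proof of part 1), and Section \ref{SEXIST} that of part 2). We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The norm on $\R^d$ is the maximum norm, and $\tau:=\min_j\tau_j$. We often use that concavity gives $\omega_j(\sigma t)\geq\sigma\omega_j(t)$ for $0\leq\sigma\leq1$.

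\section{Minimality of the actions}\label{SMIN}

Lowering $\tau_j$ or $\beta_j$ enlarges the class of actions, and after lowering $\tau_j$ we may choose $\beta_j$ freely. So in this section we assume that
\[
\sum_j\tau_j=1\qquad\text{and}\qquad\sum_j\beta_j=d-1.
\]
We fix a free action of class $(\omega_1,\dots,\omega_d)$. The constants may depend on it.

\subsection{Preliminary results on distortion}

For $k\geq1$ let
\[
R_{k,j}:=\big\lceil e^{\tau_jk}\,k^{\tau_j+\beta_j-1}\big\rceil,\qquad\text{so that}\qquad\prod_jR_{k,j}\asymp e^k.
\]
For $s\geq1$ put $sB_k:=\{g\in\Z^d:|g_j|\leq sR_{k,j}\ \forall j\}$, and $B_k:=1B_k$. Since $R_{k+1,j}/R_{k,j}\to e^{\tau_j}$, there are $k_0\geq2$ and $\lambda>1$ such that
\begin{equation}\label{RATIO}
\lambda\leq R_{k+1,j}/R_{k,j}\leq3\qquad\forall\,k\geq k_0,\quad1\leq j\leq d.
\end{equation}
We denote by $\Dist(f,J)$ the oscillation of $\log Df$ on an arc $J$, and we put $c:=1-\max_j\tau_j\in(0,1)$.

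\begin{lemma}\label{PATH}
For all $\eta>0$ and $C_0\geq1$ there is $C_1$ with the following property. Let $k>k_0$, let $h\in B_k$, and let $J$ be an arc such that $\sum_{g\in3B_k}|f_g(J)|\leq C_0$. Then there is $X\in\Z^d$ such that
\[
\Dist(f_X,J)\leq\eta\log k+C_1\qquad\text{and}\qquad\Dist(f_h,f_X(J))\leq C_1k^{-c}.
\]
\end{lemma}

\begin{proof}
Let $\ell_g:=|f_g(J)|$, and give the edge $\{g,g+e_j\}$ of $\Z^d$ the cost $\omega_j(\ell_g)$. By \eqref{CLASS} and the chain rule, $\Dist(f_{g'-g},f_g(J))$ is at most a constant times the total cost of any path from $g$ to $g'$.

For $k_0\leq i\leq k$ choose independent points $X_i$, each uniformly distributed among the integer points of $\prod_j[R_{i,j},2R_{i,j})$. Join $0$ to $X_{k_0}$, and each $X_i$ to $X_{i+1}$, by the shortest path that changes the coordinates in the order $1,\dots,d$. The path from $X_i$ to $X_{i+1}$ stays in
\[
E_i:=\Z^d\cap\prod_j[R_{i,j},2R_{i+1,j})\subset3B_k.
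\]
We have $\#E_i\lesssim e^i$, and by \eqref{RATIO} each point belongs to a bounded number of the sets $E_i$. This path uses a given edge of direction $j$ with probability at most $\prod_{l\neq j}R_{i,l}^{-1}\lesssim R_{i,j}e^{-i}$.

Fix $s\in(0,1)$ and let $t_i:=se^{-i}/i$. If $i$ is large in terms of $s$, then $R_{i,j}\,\omega_j(t_i)\leq2s^{\tau}/i$. Also, $\omega_j(\ell_g)\leq\omega_j(t_i)(1+\ell_g/t_i)$. So the expected cost of the path from $X_i$ to $X_{i+1}$ is
\[
\lesssim\frac{s^\tau}{i}\,e^{-i}\sum_{g\in E_i}\Big(1+\frac{\ell_g}{t_i}\Big)\lesssim\frac{s^\tau}{i}+\frac1s\sum_{g\in E_i}\ell_g,
\]
with constants independent of $s$. The remaining initial part of the path has length bounded in terms of $s$. Summing over $i$ and choosing $s$ small, we see that for $X:=X_k$ the expectation of $\Dist(f_X,J)$ is at most $\frac\eta3\log k+O(1)$.

Now fix a shortest path from $0$ to $h$ and translate it by $X$. The translated path stays in $3B_k$, and it uses a given edge of direction $j$ with probability $\lesssim R_{k,j}e^{-k}$. By Jensen's inequality, its expected cost is
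\[
\lesssim\sum_jR_{k,j}\,\omega_j(C_0e^{-k})\lesssim C_0\sum_jk^{\tau_j-1}\lesssim C_0\,k^{-c}.
\]
By Markov's inequality, with positive probability neither of the two distortions exceeds three times its expectation.
\end{proof}

\subsection{Closest returns and wandering intervals}

Let $\|\cdot\|$ be the distance to the nearest integer, and
\[
\theta_k:=\min\{\|g\cdot\alpha\|:g\in B_k\setminus\{0\}\}>0.
\]
The pigeonhole principle gives $\theta_k\lesssim e^{-k}$. Let $k_1<k_2<\cdots$ be the integers $k>k_0$ such that $\theta_k<\theta_{k-1}$, and choose $h_n\in B_{k_n}$ with $\|h_n\cdot\alpha\|=\theta_{k_n}$. Then $h_n\notin B_{k_n-1}$. We say that an integer $M\in[1,k_n^c]$ is \emph{admissible for} $n$ if
\[
M=1\qquad\text{or}\qquad(2M+1)B_{k_n}\subset B_{k_{n+1}-1}.
\]

\begin{lemma}\label{OVERLAP}
Let $n$ be large and $M$ be admissible for $n$. Then $J:=\pi^{-1}([-M\theta_{k_n},M\theta_{k_n}])$ is an arc, and $\sum_{g\in3B_{k_n}}|f_g(J)|\leq5\cdot7^d$.
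\end{lemma}

\begin{proof}
Write $k=k_n$, $h=h_n$ and $\theta=\theta_k$. The set $J$ is an arc because $M\theta\lesssim ke^{-k}$. Cover $3B_k$ by $7^d$ boxes $E$ such that $E-E\subset B_k$. By \eqref{SEMI}, it is enough to show that no point belongs to more than five of the arcs $g\cdot\alpha+[-M\theta,M\theta]$ with $g\in E$. For $M=1$ this holds because their centres are $\theta$-separated.

Let $M>1$, and suppose that the arcs of $g,g'\in E$ intersect. There is an integer $m$ with $|m|\leq2M$ and $\|(g-g'-mh)\cdot\alpha\|\leq\theta/2$. The vector $g-g'-mh$ belongs to $B_{k_{n+1}-1}$, and $\theta_{k_{n+1}-1}=\theta$. Hence $g-g'=mh$. Since $mh\in B_k$ and $h\notin B_{k-1}$, inequality \eqref{RATIO} gives $|m|\leq2$.
\end{proof}

\begin{proof}[Proof of part 1) of Theorem \ref{TH}]
Suppose that the action is exceptional. Adding a constant to $\pi$, we may assume that $I:=\pi^{-1}(0)$ has positive length. Let $n$ be large and $M$ be admissible for $n$. Apply Lemma \ref{PATH} with $\eta=c/2$, $k=k_n$, $h=h_n$ and the arc $J$ of Lemma \ref{OVERLAP}. This arc contains $f_{mh}(I)$ for $|m|\leq M$.

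Put $L_m:=|f_{X+mh}(I)|$. For $-M\leq m<M$, the ratios $L_{m+1}/L_m$ are values of $Df_h$ on $f_X(J)$. So their logarithms differ by at most $C_1k^{-c}\leq C_1/M$. If $L_1\geq L_0$, it follows that $L_m\geq e^{-C_1}L_0$ for $1\leq m\leq M$. If $L_1<L_0$, the same bound holds for $L_{-m}$. Using the bound on $\Dist(f_X,J)$, we obtain, for one choice of the sign,
\begin{equation}\label{LARGE}
|f_{\pm mh_n}(I)|\geq e^{-2C_1}k_n^{-c/2}\,|I|\qquad\text{for }1\leq m\leq M.
\end{equation}

These intervals are disjoint, so $M\lesssim k_n^{c/2}$. Therefore $\lfloor k_n^c\rfloor$ is not admissible when $n$ is large. By \eqref{RATIO} this implies $k_{n+1}-k_n\lesssim\log k_n\lesssim\sqrt{k_n}$, and hence $k_n\lesssim n^2$. Now apply \eqref{LARGE} with $M=1$. The vectors $\pm h_n$ are all distinct, so
\[
1\geq\sum_{g\in\Z^d}|f_g(I)|\gtrsim\sum_{n\text{ large}}n^{-c}=\infty,
\]
which is a contradiction.
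\end{proof}

\section{Existence of exceptional actions of critical regularity}\label{SEXIST}

If $\sum\tau_j<1$, we can increase all the $\tau_j$ until their sum is $1$ and replace the $\beta_j$ by $0$. This makes the class of actions smaller. So part 2) of Theorem \ref{TH} follows from the next theorem.

\begin{theorem}\label{TH2}
Suppose that $\sum\tau_j=1$ and $\sum\beta_j<d-1$. Then there is an exceptional free action of class $(\omega_1,\dots,\omega_d)$ whose minimal Cantor set has positive Lebesgue measure. The rotation numbers and the constant $C$ in \eqref{CLASS} can be taken arbitrarily small.
\end{theorem}

We keep these hypotheses until the end of the section. We work on the suspension of the rotations, which is the quotient of $\R^d\times\R$ by the lattice
\[
\Gamma_\alpha:=\{(g,m+g\cdot\alpha):g\in\Z^d,\ m\in\Z\}.
\]
For a point $(p,x)\in\R^d\times\R$ we call $p$ the horizontal part and $x$ the vertical part. We write $\partial_j$ for $\partial/\partial p_j$.

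\begin{definition}{\bf (Weights)}
Let $\Gamma$ be a lattice in $\R^d\times\R$. A \emph{weight} for $\Gamma$ is a continuous $\Gamma$-periodic function $\rho\geq1$ whose derivatives $\partial_j\rho$ exist and are continuous. It assigns to vertical segments the length
\[
\rho[p;x,x']:=\Big|\int_x^{x'}\rho(p,y)\,dy\Big|.
\]
The weight is \emph{of type} $(\eps,\delta,t)$ if the following hold for all $j$, $p$, $x$ and $x'$.

\smallskip
\noindent{\bf P1)} $|\partial_j\log\rho|\leq1$.

\noindent{\bf P2)} $|\partial_j\log\rho(p,x)-\partial_j\log\rho(p,x')|\leq\eps\,\omega_j(\rho[p;x,x'])$.

\noindent{\bf P3)} The mean value of $\rho$ on $\R^{d+1}/\Gamma$ is at most $1+\eps$.

\noindent{\bf P4)} $\rho[0;0,t]\geq\delta$.
\end{definition}

\noindent{\bf Assertion A:} For every $\eps\in(0,1)$ there are $\delta>0$ and a totally irrational $\alpha\in[-\eps,\eps]^d$ such that, for every $t>0$, the lattice $\Gamma_\alpha$ has a weight of type $(\eps,\delta,t)$.

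\begin{proof}[Proof of Theorem \ref{TH2} from Assertion A]
Let $\rho$ be a weight for $\Gamma_\alpha$ of type $(\eps,\delta,t)$, and let $M:=\rho[0;0,1]$. The unit cube is a fundamental domain of $\Gamma_\alpha$, so {\bf P1} and {\bf P3} give $1\leq M\leq2e^d$. Define circle diffeomorphisms by
\[
H_t(x):=\frac1M\int_0^x\rho(0,y)\,dy\qquad\text{and}\qquad f_{j,t}(H_t(x)):=H_t(x+\alpha_j).
\]
The maps $f_{1,t},\dots,f_{d,t}$ commute. Since $\rho(0,x+\alpha_j)=\rho(-e_j,x)$, we have
\[
\log Df_{j,t}(H_t(x))=-\int_0^1\partial_j\log\rho(-se_j,x)\,ds.
\]
By {\bf P1}, this is at most $1$ in absolute value, and $\rho[-se_j;x,x']\leq eM|H_t(x)-H_t(x')|$ for $0\leq s\leq1$. So, by {\bf P2}, the maps $f_{j,t}$ satisfy \eqref{CLASS} with $C=2e^{d+1}\eps$. Moreover, $H_t^{-1}$ is $2e^d$-Lipschitz because $\rho\geq1$. By {\bf P4}, it sends $I:=[0,\delta/(2e^d)]$ into $[0,t]$.

By the Arzel\`a--Ascoli theorem, along a sequence $t\to0$ the maps $f_{j,t}$ converge in the $C^1$ topology to commuting diffeomorphisms $f_j$, and $H_t^{-1}$ converges uniformly to a monotone Lipschitz map $\pi$ of degree one. The limits satisfy \eqref{SEMI}, and \eqref{CLASS} with the same constant. The action is free because $\alpha$ is totally irrational, and it is exceptional because $\pi$ is constant on $I$. The Lipschitz map $\pi$ sends the minimal set onto $\T$, so this set has positive measure.
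\end{proof}

The plan for Assertion A is as follows. In Subsection \ref{SLATTICE} we choose $\alpha$ so that a sequence of rescalings $\Gamma_1,\Gamma_2,\dots$ of $\Gamma_0=\Gamma_\alpha$ have bounded geometry and contain an almost vertical vector. In Subsection \ref{SINSERT} we turn a weight for $\Gamma_{n+1}$ into a weight for $\Gamma_n$. Undoing the rescaling shortens the segment of {\bf P4}, and we restore its length by an insertion in a thin tube around the almost vertical vector. Starting with the constant weight for $\Gamma_n$, with $n$ arbitrarily large, we then descend to $\Gamma_0$.

We order the generators so that the pairs $(\tau_j,\beta_j)$ are lexicographically non-increasing, and we put
\[
\bar\beta:=\frac1d\sum_j\beta_j,\qquad b:=\max_j|\beta_j|,\qquad\gamma:=1-\frac1d-\bar\beta.
\]
The hypothesis $\sum\beta_j<d-1$ means that $\gamma>0$. Given a large number $\Lambda_0$, let
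\begin{equation}\label{SCALES}
\Lambda_{n+1}:=\Lambda_n^{2+12b/\gamma}\qquad\text{and}\qquad K_{n,j}:=e^{\tau_j\Lambda_n}\Lambda_n^{\beta_j-\bar\beta}.
\end{equation}
Then $\prod_jK_{n,j}=e^{\Lambda_n}$ and $K_{n,1}\geq\dots\geq K_{n,d}$, and all these numbers are large. From now on the implied constants depend only on $d$ and the moduli. In particular, they do not depend on $n$ or $\Lambda_0$.

\subsection{Choice of the rotation vector}\label{SLATTICE}

As in Dani's correspondence \cite{D85}, we express the arithmetic of $\alpha$ through diagonal rescalings of $\Gamma_\alpha$.

\begin{lemma}\label{LATTICE}
If $\Lambda_0$ is large enough, there are a totally irrational $\alpha$ with $|\alpha|\leq2/K_{0,1}$ and numbers $q_n\asymp e^{\Lambda_n}$ with the following properties. Let
\[
D_n(p,x):=\Big(\frac{p_1}{K_{n,1}},\dots,\frac{p_d}{K_{n,d}},\,q_nx\Big),\qquad\Gamma_0:=\Gamma_\alpha,\qquad\Gamma_{n+1}:=D_n\Gamma_n.
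\]
Then, for every $n\geq0$:

1) $\Gamma_{n+1}$ has covolume $\asymp1$ and contains a vector $(\xi,1)$ with $|\xi_j|\leq2/K_{n,j}$ for all $j$;

2) every $(p,x)\in\Gamma_{n+1}\setminus\Z(\xi,1)$ satisfies $|p-x\xi|\geq1/2$.
\end{lemma}

\begin{proof}
\emph{Horizontal parts.} Define the horizontal part at level $n$ of $(g,m)\in\Z^d\times\Z$ as the vector with coordinates $g_j/(K_{0,j}\cdots K_{n-1,j})$. It does not depend on $\alpha$. Call a matrix \emph{reduced} if it is upper triangular, with ones on the diagonal and all entries in $[-1,1]$. Fix a small $\eta>0$ depending only on $d$.

For each $n$ we construct a basis $v_0,\dots,v_d$ of $\Z^{d+1}$ with the following property at level $n$. The horizontal part of $v_0$ has norm at most $1$, and the matrix $P$ whose columns are the horizontal parts of $v_1,\dots,v_d$ is entrywise within $\eta$ of a reduced matrix. For $n=0$ take $v_0=(0,1)$ and $v_j=(e_j,0)$.

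Suppose that the basis of level $n$ is given, and write $K_j=K_{n,j}$. Let $P_j$ be the submatrix of $P$ with rows and columns $j,\dots,d$. If $\eta$ is small, $P_j$ is invertible and $|P_j^{-1}e_j-e_j|\leq1/8$. Let $(c_{ij})_{j\leq i\leq d}$ be an integer vector nearest to $K_jP_j^{-1}e_j$. Then
\begin{equation}\label{CIJ}
|c_{jj}-K_j|\leq K_j/4\qquad\text{and}\qquad|c_{ij}|\leq K_j/4\quad\text{for }i>j.
\end{equation}
Put
\begin{equation}\label{BASIS}
v_0':=v_d\qquad\text{and}\qquad v_j'':=\sum_{i\geq j}c_{ij}v_i-v_{j-1}\quad\text{for }1\leq j\leq d.
\end{equation}
These vectors form a basis, since $v_d,v_{d-1},\dots,v_0$ can be recovered from them in turn. At level $n$, the $i$-th horizontal coordinate of $v_j''$ is $O(1)$ if $i>j$, is $K_j+O(1)$ if $i=j$, and is $O(K_j)$ if $i<j$. At level $n+1$ it is divided by $K_i$, and $K_i\geq K_j$ for $i<j$. So the horizontal matrix of $v_1'',\dots,v_d''$ at level $n+1$ is within $O(1/K_d)$ of a bounded upper triangular matrix with ones on the diagonal.

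A bounded number of elementary integer column operations makes this last matrix reduced. The same operations turn $v_1'',\dots,v_d''$ into vectors $v_1',\dots,v_d'$ whose horizontal matrix is within $O(1/K_d)$ of a reduced matrix $V$. The horizontal part $\xi$ of $v_0'$ at level $n+1$ satisfies $|\xi_j|\leq2/K_j$. We take $v_0',\dots,v_d'$ as the basis of level $n+1$.

\smallskip
\emph{Vertical parts.} Let $\mathcal C_n$ be the closed cone of the linear forms $a$ on $\R^{d+1}$ such that $|a(v_j)|\leq a(v_0)$ for every vector $v_j$ of the basis of level $n$. Let $a\in\mathcal C_{n+1}\setminus\{0\}$. Then $a(v_d)=a(v_0')>0$ and $|a(v_j'')|\lesssim a(v_d)$. We claim that
\begin{equation}\label{VERTICAL}
\tfrac12K_j\,a(v_j)\leq a(v_{j-1})\leq2K_j\,a(v_j)\qquad\text{for }j=d,\dots,1.
\end{equation}
Indeed, if this holds for the indices larger than $j$, then $0<a(v_i)\leq2a(v_j)/K_d$ for $i>j$. So \eqref{CIJ} and \eqref{BASIS} give $a(v_{j-1})=\big(c_{jj}+O(K_j/K_d)\big)a(v_j)$, which proves the claim for $j$.

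Hence $\mathcal C_{n+1}\subset\mathcal C_n$, and by compactness some form $a\neq0$ belongs to all these cones. We normalize it by $a(0,1)=1$ and put $\alpha_j:=a(e_j,0)$. At level $n$ we put $q_n:=a(v_0)/a(v_0')$. By \eqref{VERTICAL}, $|\alpha|\leq2/K_{0,1}$ and $q_n\asymp e^{\Lambda_n}$.

\smallskip
\emph{Conclusion.} The basis of level $n+1$ gives a basis of $\Gamma_{n+1}$. Its first vector is $(\xi,1)$, and the others have vertical parts in $[-1,1]$. The map $(p,x)\mapsto p-x\xi$ sends these other vectors to the columns of a matrix $V+O(1/K_d)$, whose determinant is the covolume of $\Gamma_{n+1}$. This proves 1). The inverse of $V$ is bounded, and $|Vk|\geq1$ for all $k\in\Z^d\setminus\{0\}$, as the last non-zero coordinate of $k$ shows. This proves 2).

If $\alpha$ were not totally irrational, $\Gamma_0$ would contain a non-zero horizontal vector. Its images in the lattices $\Gamma_n$ would tend to $0$, contradicting 2).
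\end{proof}

\subsection{Insertion of length along the orbit}\label{SINSERT}

For a large number $\Lambda$ we define $\eps$, $w$, $T$, $\nu$ and $\delta$, in this order, by
\begin{equation}\label{PARAM}
\eps=\Lambda^{-\gamma/4},\quad w=\Lambda^{-1/d-\gamma/2},\quad T^\tau=\frac{\Lambda^{3b}}{w\eps^2},\quad\Lambda^{\nu\tau}=\frac{\Lambda^{2b}\,T}{w},\quad\delta=\Lambda^{-\nu-1}.
\end{equation}
Then $T$ is a fixed positive power of $\Lambda$, the exponent $\nu>0$ does not depend on $\Lambda$, and $T\leq\Lambda^\nu$. We write $\eps_n$ and $\delta_n$ for the values of $\eps$ and $\delta$ at $\Lambda=\Lambda_n$.

\begin{proposition}\label{STEP}
If $\Lambda_0$ is large enough, the following holds for all $n\geq0$ and $t\in(0,1/2]$. If $\Gamma_{n+1}$ has a weight of type $(\eps_{n+1},\delta_{n+1},t)$, then $\Gamma_n$ has a weight of type $(\eps_n,\delta_n,t/q_n)$.
\end{proposition}

\begin{proof}
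We drop the index $n$ and replace the index $n+1$ by a prime. Let $\rho'$ be the given weight for $\Gamma'$, and let $(\xi,1)\in\Gamma'$ be the vector of Lemma \ref{LATTICE}. By \eqref{SCALES} and \eqref{PARAM},
\begin{equation}\label{NEXT}
\eps'=\eps^2\Lambda^{-3b}\qquad\text{and}\qquad S:=\log(1/\delta')\asymp\log\Lambda.
\end{equation}
In particular, $S\eps^2=o(\eps)$ as $\Lambda\to\infty$.

We will construct a weight $\hat\rho\geq\rho'$ for $\Gamma'$ and put $\rho:=\hat\rho\circ D$. Property {\bf P2} for $\rho$ is then equivalent to
\begin{equation}\label{GOAL}
|\partial_j\log\hat\rho(p,x)-\partial_j\log\hat\rho(p,x')|\leq\eps\,\hat\omega_j(\hat\rho[p;x,x']),\quad\text{where }\hat\omega_j(s):=K_j\,\omega_j(s/q).
\end{equation}
The function $\hat\omega_j$ is concave and non-decreasing, and for $0<s\leq e^\Lambda$ we have
\[
\hat\omega_j(s)\asymp s^{\tau_j}\Lambda^{\beta_j-\bar\beta}\big(\log(2+q/s)\big)^{-\beta_j}.
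\]
It follows that
\begin{align}
\hat\omega_j(s)&\gtrsim\Lambda^{-3b}\,\omega_j(s)&&\text{for }s>0,\label{OM1}\\
\hat\omega_j(s)&\gtrsim\Lambda^{-3b}\,s^{\tau_j}&&\text{for }1\leq s\leq e^\Lambda,\label{OM2}\\
\hat\omega_j(s)&\asymp\Lambda^{-\bar\beta}\,s^{\tau_j}&&\text{for }1\leq s\leq e^{\Lambda/2}.\label{OM3}
\end{align}
For \eqref{OM1} we use $1\leq\log(2+q/s)/\log(2+1/s)\lesssim\Lambda$ when $s\leq1$, and the boundedness of $\omega_j$ when $s\geq1$.

\medskip
\noindent{\bf The inserted lengths.} Define a $C^2$ function on $\R^d$ by
\[
u(z):=-\frac12\log\Big(e^{-2\Lambda}\Lambda^{2\nu}+\sum_j|z_j/w|^{2/\tau_j}\Big).
\]
Its maximum is $u(0)=\Lambda-\nu\log\Lambda\geq\Lambda/2$. The definition gives the first of the following bounds, and differentiation gives the other two:
\begin{equation}\label{DU}
|z_j|\leq we^{-\tau_ju(z)},\qquad|\partial_ju|\lesssim\frac{e^{\tau_ju}}{w},\qquad|\partial_i\partial_ju|\lesssim\frac{e^{(\tau_i+\tau_j)u}}{w^2}.
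\end{equation}
By the choice of $\nu$,
\begin{equation}\label{SMALL}
\frac{e^{\tau_ju}}{w}\leq\frac{e^{\tau_j\Lambda}\Lambda^{-\nu\tau}}{w}\leq\frac{K_j}{T}.
\end{equation}
Let $U(p,x):=u(p-x\xi)$. Since $|\xi_i|\leq2/K_i$, inequalities \eqref{DU} and \eqref{SMALL} show that $U$ varies slowly on vertical lines:
\begin{equation}\label{SLOW}
|\partial_xU|\lesssim\frac1T\qquad\text{and}\qquad|\partial_x\partial_jU|\lesssim\frac{e^{\tau_jU}}{wT}.
\end{equation}

Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Put
\[
Y(x):=\min\{1,\,2\rho'[0;0,x]\},\qquad\zeta(p):=\exp\big(-S\chi(u(p)/\Lambda)\big)\in[\delta',1],
\]
and define
\[
N:=\exp\big(U\chi(U)\big)\qquad\text{and}\qquad A(p,x):=\frac1{\zeta(p)+(1-\zeta(p))\,Y(x)}.
\]
Both functions are at least $1$, and $e^{U-1}\leq N\leq\max\{1,e^U\}$. The factor $N$ inserts length in a tube around the line $\R(\xi,1)$. The factor $A$ concentrates length near $x=0$, more and more as $p$ approaches $0$.

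We have $N=1$ outside the tube $\mathcal T:=\{U>0\}$, which is contained in $\{|p-x\xi|<w\}$. Both $N$ and $\mathcal T$ are invariant under $(\xi,1)$. By Lemma \ref{LATTICE}, the translates of $\mathcal T$ indexed by $\Gamma'/\Z(\xi,1)$ are pairwise disjoint. Since $\rho'\geq1$, we have $A=1$ outside
\[
\mathcal O:=\{(p,x):u(p)>\Lambda/4,\ |x|<1/2\}.
\]
By \eqref{SLOW} this set is contained in $\mathcal T$, so its translates by $\Gamma'$ are pairwise disjoint. Let $\tilde N$ and $\tilde A$ be the locally finite products of the corresponding translates of $N$ and of $A$. We define
\[
\hat\rho:=\rho'\,\tilde N\tilde A\qquad\text{and}\qquad\rho:=\hat\rho\circ D.
\]
These are weights for $\Gamma'$ and $\Gamma$, respectively.

We record two facts. First, {\bf P1} for $\rho'$ gives
\begin{equation}\label{COMPARE}
\rho'(p,x)\asymp\rho'(0,x)\qquad\text{for }|p|\leq1.
\end{equation}
Second, differentiation gives
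\begin{equation}\label{DA}
\partial_j\log A=\frac S\Lambda\,\chi'(u(p)/\Lambda)\,\partial_ju(p)\,Z,\qquad\text{where }Z:=\zeta(1-Y)A\in[0,1].
\end{equation}
As a function of $Y$, the quantity $Z$ has derivative $-\zeta A^2$, whose absolute value is at most $A$. We now check the four properties for $\rho$.

\medskip
\noindent{\bf P1)} At each point, at most one translate of $N$ and one translate of $A$ have a non-zero horizontal derivative. So \eqref{DU}, \eqref{SMALL} and \eqref{DA} give
\[
|\partial_j\log\hat\rho|\leq1+O(K_j/T)\leq K_j.
\]
Hence $|\partial_j\log\rho|\leq1$.

\medskip
\noindent{\bf P2)} Fix $j$, $p$, $x$ and $x'$, and let $L:=\hat\rho[p;x,x']$. For a positive function $F$ write
\[
\Delta F:=|\partial_j\log F(p,x)-\partial_j\log F(p,x')|.
\]
At most two translates of $N$ and two translates of $A$ contribute to $\Delta\hat\rho$. Since $\hat\rho$ is periodic and $S\eps^2=o(\eps)$, inequality \eqref{GOAL} will follow if we show, for all $p$, $x$ and $x'$, that
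\begin{equation}\label{THREE}
\Delta\rho',\ \Delta N,\ \Delta A\ \lesssim\ S\eps^2\,\hat\omega_j(L).
\end{equation}

\emph{The old weight.} As $\hat\rho\geq\rho'$, property {\bf P2} for $\rho'$ gives $\Delta\rho'\leq\eps'\omega_j(L)$. By \eqref{NEXT} and \eqref{OM1}, this is $\lesssim\eps^2\hat\omega_j(L)$.

\emph{The factor $N$.} We may assume that $U_0:=U(p,x)\geq U(p,x')$. We may also assume that $U_0>0$, since otherwise $\Delta N=0$. Let $\sigma:=\min\{1,|x-x'|/T\}$. By \eqref{SLOW}, $U(p,y)=U_0+O(1)$ when $|y-x|\leq T$. Using \eqref{DU} and \eqref{SLOW} if $\sigma<1$, and \eqref{DU} at the two endpoints if $\sigma=1$, we get
\[
\Delta N\lesssim\sigma e^{\tau_jU_0}/w.
\]
The segment from $x$ to $x'$ begins with a segment of length $\sigma T$ on which $\hat\rho\geq N\gtrsim e^{U_0}$. So $L\gtrsim\sigma Te^{U_0}$. Since $1\leq Te^{U_0}\leq e^\Lambda$, concavity, \eqref{OM2} and \eqref{PARAM} give
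\[
\hat\omega_j(L)\gtrsim\sigma\Lambda^{-3b}\,T^\tau e^{\tau_jU_0}=\frac{\sigma e^{\tau_jU_0}}{w\eps^2}.
\]
Thus $\Delta N\lesssim\eps^2\hat\omega_j(L)$.

\emph{The factor $A$.} By \eqref{DA}, we may assume that $\Lambda/4\leq u(p)\leq\Lambda/2$. Let $E$ be the part of the segment from $x$ to $x'$ that lies in $[-1/2,1/2]$, and let
\[
\sigma:=\min\Big\{1,\ 2\int_EA(p,y)\,\rho'(0,y)\,dy\Big\}.
\]
We have $|Y'(y)|\leq2\rho'(0,y)$ almost everywhere, and $Y=1$ outside $[-1/2,1/2]$. Hence $|Z(p,x)-Z(p,x')|\leq\sigma$, and
\[
\Delta A\lesssim\frac{S}{\Lambda w}\,\sigma e^{\tau_ju(p)}.
\]
For $y\in E$ we have $N(p,y)\gtrsim e^{u(p)}$ by \eqref{SLOW}. Together with \eqref{COMPARE}, this gives $L\gtrsim\sigma e^{u(p)}$. So $\hat\omega_j(L)\gtrsim\sigma\Lambda^{-\bar\beta}e^{\tau_ju(p)}$ by \eqref{OM3}, and
\begin{equation}\label{USE1}
\Delta A\lesssim\frac{S\Lambda^{\bar\beta-1}}{w}\,\hat\omega_j(L)=S\Lambda^{-\gamma/2}\,\hat\omega_j(L)=S\eps^2\,\hat\omega_j(L).
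\end{equation}
This completes the proof of \eqref{THREE}.

\medskip
\noindent{\bf P3)} By Lemma \ref{LATTICE}, the box $\{|p|\leq1/8,\ |x|<1/2\}$ embeds in $\R^{d+1}/\Gamma'$, which has volume $\asymp1$. So {\bf P3} for $\rho'$ and \eqref{COMPARE} give $\rho'[0;-1/2,1/2]\lesssim1$. Since $A\leq1/\max\{\delta',Y\}$, we deduce that for every $p$
\begin{equation}\label{FIBRE}
\int_{-1/2}^{1/2}A(p,x)\,\rho'(0,x)\,dx\lesssim1+\int_0^1\frac{dY}{\max\{\delta',Y\}}\lesssim S.
\end{equation}

We have $\hat\rho=\rho'$ outside the translates of $\mathcal T_0:=\mathcal T\cap\{|x|\leq1/2\}$. On $\mathcal T_0$ we have $\hat\rho=\rho'NA$ and $|p|\leq1$. By \eqref{SLOW}, we also have $u(p)\geq-1$ and $N\lesssim e^{u(p)}$ there. By \eqref{DU} and $\sum\tau_j=1$, the set $\{u\geq s\}$ has volume at most $(2w)^de^{-s}$. Summing over the integers $s\in[-1,\Lambda]$, and using \eqref{COMPARE} and \eqref{FIBRE}, we obtain
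\begin{equation}\label{USE2}
\int_{\mathcal T_0}\hat\rho\lesssim S\int_{\{u\geq-1\}}e^{u(p)}\,dp\lesssim S\Lambda w^d=S\Lambda^{-d\gamma/2}\leq S\eps^2.
\end{equation}
The weights $\rho$ and $\hat\rho$ have the same mean value, which is therefore at most $1+\eps'+O(S\eps^2)\leq1+\eps$.

\medskip
\noindent{\bf P4)} We have $\zeta(0)=\delta'$. By {\bf P4} for $\rho'$, the segment $[0,t]$ has an initial part of $\rho'$-length $\delta'/2$. On this part $Y\leq\delta'$, so $A(0,x)\geq1/(2\delta')$. Also, $N(0,x)\gtrsim e^{u(0)}=e^\Lambda\Lambda^{-\nu}$ there. Hence
\[
\rho[0;0,t/q]=\frac1q\,\hat\rho[0;0,t]\gtrsim\Lambda^{-\nu}=\Lambda\delta.
\]
For large $\Lambda$ this gives $\rho[0;0,t/q]\geq\delta$.
\end{proof}

\begin{proof}[Proof of Assertion A]
Given $\eps\in(0,1)$, choose $\Lambda_0$ so large that Lemma \ref{LATTICE} and Proposition \ref{STEP} apply, and that $\eps_0\leq\eps$, $2/K_{0,1}\leq\eps$ and $\delta_0\leq1/2$. For every $n$, the constant function $1$ is a weight for $\Gamma_n$ of type $(\eps_n,\delta_n,1/2)$. Applying Proposition \ref{STEP} $n$ times, we obtain a weight for $\Gamma_\alpha$ of type
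\[
\Big(\eps_0,\ \delta_0,\ \frac1{2q_0\cdots q_{n-1}}\Big).
\]
The last parameter tends to $0$ as $n\to\infty$, and {\bf P4} is preserved when $t$ increases. So Assertion A holds with $\delta=\delta_0$. This proves Theorem \ref{TH2}, and with it part 2) of Theorem \ref{TH}. Corollary \ref{COR} is the case $\beta_1=\dots=\beta_d=0$.
\end{proof}

\begin{remark} We end with three comments on the construction.

\noindent{\bf 1.} The threshold comes from the two constraints on the width $w$ of the tube. The regularity estimate \eqref{USE1} needs $w$ to be much larger than $\Lambda^{\bar\beta-1}$. The estimate \eqref{USE2} of the inserted length needs $w$ to be much smaller than $\Lambda^{-1/d}$. These are compatible exactly when $\sum\beta_j<d-1$.

\noindent{\bf 2.} On the circle, the almost vertical vector $(\xi,1)$ corresponds to a group element that sends each enlarged interval to an adjacent one. This is a finite version of the lexicographic arrangement used by Pixton \cite{P77} and Tsuboi \cite{T95} for actions on the interval. It accounts for the gain $T^\tau$ in the estimate of $\Delta N$.

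\noindent{\bf 3.} The rotation vectors of Lemma \ref{LATTICE} are of Liouville type. Theorem \ref{TH} does not decide whether exceptional actions of class $C^{1+1/d}$ exist for a prescribed rotation vector, for instance a badly approximable one.
\end{remark}

\end{document}
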